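\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Den}{Den}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\pr}{pr}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\bV}{\mathbb V}
\newcommand{\bX}{\mathbb X}
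\newcommand{\bF}{\mathbb F}
\newcommand{\bE}{\overline{\mathbb E}}
\newcommand{\cE}{\overline{\mathcal E}}
\newcommand{\Lf}{L^\flat}
\newcommand{\ot}{\otimes^{\mathbb L}}
\newcommand{\red}{\mathrm{red}}

\title{A short local proof of the Kudla--Rapoport conjecture at unramified maximal parahoric level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short, local and unconditional proof of the Kudla--Rapoport conjecture for $\cZ$-cycles on unitary Rapoport--Zink spaces with maximal parahoric level at an unramified prime, in the form stated by Cho, He and Zhang. We show that both sides satisfy one inductive relation. The main geometric step is the local modularity of every curve in the reduced locus, which we obtain from a top Chern class on a projective bundle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
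Kudla and Rapoport \cite{KR} conjectured that intersection numbers of special divisors on unitary Rapoport--Zink spaces are central derivatives of hermitian local densities. This is the local form of the arithmetic Siegel--Weil formula at an inert prime. Li and Zhang \cite{LZ} proved it at hyperspecial and almost self-dual level.

At a general maximal parahoric level the space has bad reduction, and the derivative needs correction terms. Sankaran \cite{San} treated rank two, and Cho \cite{Cho22} stated a conjecture in every rank. Cho, He and Zhang \cite[Theorem 1.5]{CHZ} proved it for $\cZ$-cycles, assuming a Tate-type statement about curves on Deligne--Lusztig varieties \cite[Conjecture 6.3]{CHZ}. They verified that statement in several cases. Luo \cite{Luo} then gave an unconditional proof, which also covers mixed cycles and all $p$-adic base fields with $p$ odd. His proof is global. It uses integral models of Shimura varieties, the modularity of arithmetic generating series, and the archimedean arithmetic Siegel--Weil formula.

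Here we prove the theorem of \cite{CHZ} without its hypothesis, by a local argument that treats all levels at once.

\subsection{Kudla--Rapoport conjecture}
Let $p$ be an odd prime, $F_0/\mathbb Q_p$ a finite unramified extension with residue field $\bF_q$ and uniformizer $\pi$, and $F/F_0$ the unramified quadratic extension. For $n\ge1$ and $0\le h\le n$, let $\cN=\cN_n^{[h]}$ be the unitary Rapoport--Zink space of signature $(1,n-1)$ and type $h$. Its space $\bV$ of special homomorphisms is the $n$-dimensional hermitian space whose lattices have valuation $\equiv h+1\pmod 2$. Each nonzero $x\in\bV$ defines divisors $\cZ(x)$ and $\cY(x)$ on $\cN$; see \S\ref{sec:RZ}. For a lattice $L\subset\bV$ with basis $x_1,\dots,x_n$, put
\[
\Int_{n,h}(L)=\chi\bigl(\cN,\cO_{\cZ(x_1)}\ot\cdots\ot\cO_{\cZ(x_n)}\bigr).
\]

Let $I_{n,h}$ be the lattice with Gram matrix $\mathrm{diag}(1_{n-h},\pi 1_h)$, and let $I_k=I_{k,0}$. The local density polynomial is characterized by $\Den(M,L,(-q)^{-k})=\Den(M\perp I_k,L)$ for $k\ge0$. Put
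\[
\Den'_{n,h}(L)=\frac{-\frac{d}{dX}\big|_{X=1}\Den(I_{n,h},L,X)}{\Den(I_{n,h},I_{n,h})},
\qquad
\Den_{n,t}(L)=\frac{\Den(I_{n,t},L)}{\Den(I_{n,t},I_{n,t})}.
\]
The modified derived density of \cite{CHZ} is
\[
\partial\!\Den_{n,h}=\Den'_{n,h}+\sum_{0\le t<h,\ t\not\equiv h\ (2)}c_{n,h,t}\Den_{n,t}.
\]
The constants $c_{n,h,t}$ are the unique ones for which it vanishes on the vertex lattices in $\bV$ of type less than $h$.

\begin{theorem}[proved in \S\ref{sec:proof}]\label{thm:main}
For all $n$ and $h$, and every lattice $L\subset\bV$ of rank $n$,
\[
\Int_{n,h}(L)=\partial\!\Den_{n,h}(L).
\]
Moreover $c_{n,h,t}=(-q)^{-(h-t)(h+t+1)/2}/(1-(-q)^{t-h})$.
\end{theorem}

These constants agree with those obtained from Cho's formulation in \cite[\S8]{CHZ}.

The Tate-type hypothesis is replaced by the following theorem. For a smooth connected projective curve $C$ with a morphism to $\cN_\red$, and a Cartier divisor $D$ on $\cN$, write $\Int_C(D)=\deg\cO(D)|_C$.

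\begin{theorem}[proved in \S\ref{sec:mod}]\label{thm:mod}
For every such $C$, the functions $\Int_C(\cZ(\cdot))$ and $\Int_C(\cY(\cdot))$ extend to Schwartz functions on $\bV$. The Fourier transform of the first is $-q^{-h}$ times the second.
\end{theorem}

\begin{remark}
This was proved for $h=0$ in \cite{LZ}, for special curves in \cite{Zha}, and for some further levels in \cite{CHZ}. Together with Proposition \ref{prop:dec}, it gives the local modularity conjecture \cite[Conjecture 6.1]{CHZ}. We neither use nor prove \cite[Conjecture 6.3]{CHZ}, and we do not treat the mixed cycles of \cite{Luo}.
\end{remark}

\subsection{Strategy and novelty}\label{sec:strategy}
Fix a lattice $\Lf\subset\bV$ of rank $n-1$. For a function $\phi$ on $\bV\setminus\Lf_F$ and a nonzero vector $x\perp\Lf$, put
\[
\Delta\phi(x)=\int_{\Lf_F}\bigl(\phi(y+x)-\phi(y+\pi^{-1}x)\bigr)\,dy .
\]
If $f$ is a function of rank $n$ lattices, $\Delta f(\Lf,x)$ denotes this quantity for $\phi(v)=f(\Lf+\langle v\rangle)$. All our $f$ vanish on nonintegral lattices, so the integral is a finite sum over cosets of $\Lf$.

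Let $W$ be the hermitian line not isometric to $Fx$, and put $V=\Lf_F\perp W$. Let $H(\Lf)$ be the set of vertex lattices of type $h$ in $V$ that contain $\Lf$.

\begin{theorem}[Propositions \ref{prop:ana} and \ref{prop:geo}]\label{thm:rel}
Let $f_{n,h}$ be either $\Int_{n,h}$ or $\Den'_{n,h}$, and set $f_{n-1,-1}=0$. If $a=\val(x)\ge1$, then
\begin{equation}\label{eq:rel}
\Delta f_{n,h}(\Lf,x)=\sum_{\Lambda\in H(\Lf)}\vol(\Lambda\cap\Lf_F)-
\begin{cases}
q^{1-h}f_{n-1,h-1}(\Lf)&\text{if }a=1,\\
0&\text{if }a\ge2.
\end{cases}
\end{equation}
\end{theorem}

The relations with $a\ge2$ determine a function from its values on vertex lattices. They force $\Int_{n,h}-\Den'_{n,h}$ to be a combination of the $\Den_{n,t}$. The relations with $a=1$ then exclude $t>h$.

On the analytic side, integrating over $y$ leaves only densities of a single vector, which are computed by Gauss sums. Thus \S\ref{sec:ana} replaces the primitive densities, $q$-identities and lattice counts of \cite[\S\S7--10]{CHZ}.

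On the geometric side, we check \eqref{eq:rel} one curve at a time. Horizontal curves reduce to $n=2$. A vertical curve carries two subbundles of a trivial bundle, related by Frobenius, and Theorem \ref{thm:mod} becomes a Chern class identity for them. We need neither the Bruhat--Tits stratification nor the cohomology of Deligne--Lusztig varieties.

Apart from foundational facts on $p$-divisible groups, their moduli and local densities, the only input is the classical computation on $\cN_2^{[0]}$ recalled in \S\ref{sec:qc}. In particular, the hyperspecial theorem of \cite{LZ} is not assumed.

Several ideas come from earlier work.
\begin{itemize}
\item Fixing $\Lf$, separating horizontal from vertical curves, describing the former by Tate modules, and using local modularity are due to Li and Zhang \cite{LZ}.
\item Integration over $\Lf_F$ underlies the partial Fourier transform of \cite{LZ2,HLSY}. It is also used to produce induction formulas in \cite{HZ}.
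\item The appearance of $(n-1,h-1)$ in the Fourier transform was discovered in \cite{CHZ}.
\item Lemma \ref{lem:lin} follows Howard \cite{How}. Lemma \ref{lem:chain} is the lattice chain argument of Rapoport--Zink \cite{RZ} and Vollaard \cite{Vol}, with the polarization omitted.
\item The bundles in Lemma \ref{lem:toy} form a toy shtuka in the sense of Ding \cite{Din}, who describes the principal horospherical divisors on their moduli by a finite Radon transform. Our lemma is a numerical version of that relation on a curve, with a direct proof. Finite Fourier transforms also explain modularity over function fields \cite{FYZ}.
\end{itemize}

\subsection{Notation and terminology}
\begin{itemize}
\item $\breve F$ is the completed maximal unramified extension of $F$, with integers $\breve O$ and residue field $\bF$. We write $\kappa=O_F/\pi$.
\item A lattice is a nondegenerate hermitian $O_F$-lattice; forms are linear in the first variable. A lattice $L$ has a Gram matrix $\mathrm{diag}(\pi^{a_i})$. The $a_i$ are its invariants, and $\val(L)=\sum a_i$. We write $\val(x)=\val((x,x))$. A vertex lattice of type $t$ is a lattice isometric to some $I_{m,t}$.
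\item Fix a character $\psi$ of $F_0$ with conductor $O_{F_0}$. Fourier transforms use the kernel $\psi(\mathrm{tr}_{F/F_0}(x,y))$ and the self-dual measure. Thus $\vol(L)=q^{-\val(L)}$ in $L_F$, and $\widehat{1}_L=\vol(L)1_{L^\vee}$.
\item For a full lattice $M$ in $V_1\perp V_2$ we have
\begin{equation}\label{eq:proj}
(\pr_{V_2}M)^\vee=M^\vee\cap V_2,\qquad \val(M)=\val(M\cap V_1)+\val(\pr_{V_2}M).
\end{equation}
By the first identity, a projection of a vertex lattice has all invariants $\le1$. By the second, the integral lattices $M\supset\Lf$ of bounded valuation in $V$ or $\bV$ have finitely many possible projections $P$ to $(\Lf)^\perp$. Each $M$ has bounded index in $(\Lf)^\vee\perp P$, so there are finitely many such $M$.
\end{itemize}

\section{Rapoport--Zink space and special cycles}\label{sec:RZ}

In this section we recall the moduli problem and prove three elementary lemmas. Heights, duals and covariant Dieudonn\'e theory are taken relative to $O_{F_0}$.

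\subsection{Special cycles}
The formal scheme $\cN$ over $\Spf\breve O$ classifies strict formal $O_{F_0}$-modules $X$ of height $2n$ with the following structure: an $O_F$-action of signature $(1,n-1)$; a compatible polarization $\lambda$ whose kernel lies in $X[\pi]$ and has order $q^{2h}$; and a framing. A framing is a quasi-isogeny modulo $\pi$ to a fixed supersingular object $\bX$ over $\bF$, preserving the action and the polarization. The space $\cN$ is locally formally of finite type, and regular of dimension $n$ \cite{RZ,Gor,Cho18}.

Let $\bE$ be the principally polarized object of signature $(0,1)$ over $\bF$, and $\cE$ its canonical lift. Put $\bV=\Hom_{O_F}(\bE,\bX)[1/\pi]$. Its form is $(x,y)=y^*x$, where $y^*=\lambda_{\bE}^{-1}y^\vee\lambda_\bX$. The group $\mathrm U(\bV)$ acts on $\cN$ by changing the framing.

The cycle $\cZ(x)$ is the locus where $x$ lifts to a homomorphism $\cE\to X$. The cycle $\cY(y)$ is the locus where $\lambda_\bX y$ lifts, or equivalently where $y^*$ lifts to $X\to\cE$. For nonzero vectors these are Cartier divisors, possibly empty (\cite[Proposition 3.5]{KR}, \cite[\S5]{Cho18}). We have $\cZ(y)\subset\cY(y)\subset\cZ(\pi y)$. Write $\cZ(L)=\bigcap_{x\in L}\cZ(x)$.

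\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item If $\cZ(L)\ne\emptyset$, then $L$ is integral. If moreover $L$ has rank $n$, the isogeny $\bE\otimes L\to X$ at a point of $\cZ(L)$ has height $\val(L)-h$. In particular $\val(L)\ge h$.
\item $\cY(y)$ is empty if $\val(y)\le-2$, or if $\val(y)=-1$ and $h=0$.
\item If $\val(y)=-1$ and $h\ge1$, then $\cY(y)\cong\cN_{n-1}^{[h-1]}$. For $x\perp y$, the divisor $\cZ(x)$ restricts to the special divisor of $x$ on this space.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x$ and $y^*$ are homomorphisms, then $(x,y)\in O_F$. This gives integrality and (2). The pullback of $\lambda$ to $\bE\otimes L$ is given by the Gram matrix of $L$, so it has height $2\val(L)$. Since $\lambda$ has height $2h$, (1) follows.

In (3), $y^*\circ\pi y$ is a unit. So over $\cY(y)$ the map $\pi y$ splits $X$ orthogonally as $\cE\times X'$, with $X'$ of signature $(1,n-2)$ and type $h-1$. The map $X\mapsto X'$ is the required isomorphism.
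\end{proof}

\subsection{Linear invariance}
The action of $O_F$ grades the Dieudonn\'e crystal as $D(X)=D_0(X)\oplus D_1(X)$, together with its Hodge filtration. By the signature condition, $\Lie_0X=D_0(X)/\Fil_0X$ and $\Fil_1X$ are line bundles. Also $\Fil\cE=D_0(\cE)$. Fix generators $\epsilon_i$ of $D_i(\cE)$.

Let $S\subset S'$ be a square-zero thickening of schemes over $\cN$. Suppose that $x$, respectively $y^*$, is a homomorphism over $S$. Evaluate the crystals on $S'$. Grothendieck--Messing theory says that
\begin{equation}\label{eq:GM}
x\text{ lifts to }S'\iff D(x)\epsilon_0\in\Fil_0X,
\qquad
y^*\text{ lifts to }S'\iff D(y^*)\Fil_1X=0 .
\end{equation}
Apply this to the divisor itself, with ideal $I$, and its thickening defined by $I^2$. The obstruction is then a surjection from $(\Lie_0X)^{-1}$, respectively $\Fil_1X$, onto the line bundle $I/I^2$. Hence
\begin{equation}\label{eq:normal}
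\cO(\cZ(x))|_{\cZ(x)}\cong\Lie_0X|_{\cZ(x)},\qquad
\cO(\cY(y))|_{\cY(y)}\cong(\Fil_1X)^{-1}|_{\cY(y)}.
\end{equation}

The finiteness of $\Int_{n,h}(L)$ will follow from Proposition \ref{prop:structure}.

\begin{lemma}\label{lem:lin}
$\Int_{n,h}(L)$ depends only on the isometry class of $L$.
\end{lemma}

\begin{proof}
Let $J$ be the ideal of $\cZ(x)\cap\cZ(x')$. By \eqref{eq:normal}, the homology sheaves of $\cO_{\cZ(x)}\ot\cO_{\cZ(x')}$ are $\cO/J$ and $\cO_{\cZ(x)}[J]\otimes(\Lie_0X)^{-1}$, where $[J]$ denotes the subsheaf killed by $J$. Neither changes if we add an $O_F$-multiple of $x$ to $x'$. Such operations and scalings by units generate $\mathrm{GL}_n(O_F)$, so the choice of basis is irrelevant. Now use the action of $\mathrm U(\bV)$.
\end{proof}

\subsection{Dieudonn\'e lattices}\label{sec:dieu}
Let $K\supset\bF$ be an algebraically closed field, and let $M_0\oplus M_1$ be the Dieudonn\'e module of $X\in\cN(K)$. Write $\mathsf V$ for Verschiebung, and put $\mathsf F=\pi\mathsf V^{-1}$ and $\tau=\pi\mathsf V^{-2}$. We normalize the $\epsilon_i$ so that $\mathsf V\epsilon_1=\epsilon_0$ and $\mathsf V\epsilon_0=\pi\epsilon_1$. Then $x\mapsto x\epsilon_0$ identifies $\bV$ with the $\tau$-invariants of $M_0[1/\pi]$. The $\tau$-stable lattices are the $\Gamma_K=\Gamma\otimes_{O_F}W(K)$ for lattices $\Gamma\subset\bV$.

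Put $A=\mathsf VM_1$ and $B=M_0$. The signature condition says that $A$ and $\tau A=\mathsf FM_1$ both have colength one in $B$. Moreover, $x$ is a homomorphism exactly when $x\in A$, and $y^*$ is a homomorphism exactly when $y^*B\subset W(K)\epsilon_0$.

\begin{lemma}\label{lem:chain}
There is a lattice $\Gamma\subset\bV$ with $\pi\Gamma_K\subset A\subset B\subset\Gamma_K$. If $d=\dim_KA/\pi\Gamma_K$, then $d<n$ and $\val(\pi\Gamma)=2d+1+h$.
\end{lemma}

\begin{proof}
Put $T_0=A$, $T_1=B$ and $T_{j+1}=T_j+\tau T_j$ for $j\ge1$. These all lie in one $\tau$-stable lattice, so there is a least $c\ge1$ with $\tau T_c=T_c$.

Suppose that $T_{j-1}$ and $\tau T_{j-1}$ have colength one in $T_j$, as they do for $j=1$. If $j<c$, the distinct lattices $T_j$ and $\tau T_j$ both contain $\tau T_{j-1}$ with colength one. So $T_j\cap\tau T_j=\tau T_{j-1}$, and the supposition holds for $j+1$.

It follows that $\pi T_c\subset T_{c-1}$. It also follows that, for $1\le j<c$, a $\tau$-stable lattice in $T_j$ lies in $T_{j-1}$. Hence $\pi T_c\subset A$, and we take $\Gamma_K=T_c$. The isogeny $\bE\otimes\pi\Gamma\to X$ has height $d+(d+1)$, so Lemma \ref{lem:basic}(1) gives the valuation.
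\end{proof}

\section{An inductive relation among local densities}\label{sec:ana}

In this section we prove Theorem \ref{thm:rel} for $\Den'_{n,h}$.

\subsection{Local density}
Choose $v_1,\dots,v_m$ independently and uniformly at random in a lattice $M$. If $L$ has rank $m$, then $\Den(M,L)$ is by definition the probability density of the matrix $((v_i,v_j))$ at a Gram matrix of $L$. Here the integral hermitian matrices have total measure one. This definition also makes sense for nonintegral $M$.

The Gram map is a submersion over the nonsingular matrices. So these densities are locally constant, and Fubini's theorem lets us compute them by choosing the vectors in any order.

We use two standard facts. Isometric embeddings $L\to I_{n,t}$ of a rank $n$ lattice, taken modulo $\mathrm U(I_{n,t})$, correspond to overlattices of $L$. Thus
\begin{equation}\label{eq:count}
\Den_{n,t}(L)=\#\{\Lambda\subset L_F:\ \Lambda\supset L,\ \Lambda\text{ a vertex lattice of type }t\}.
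\end{equation}
Also, by \cite{GY},
\begin{equation}\label{eq:self}
\Den(I_{n,h},I_{n,h})=q^{h^2}\prod_{i=1}^{h}(1-(-q)^{-i})\prod_{i=1}^{n-h}(1-(-q)^{-i}).
\end{equation}

\subsection{Densities of one vector}
Let $P$ be a lattice with invariants $b_i$. For random $z\in P$, the density of $(z,z)$ at a point depends only on the valuation $j$ of that point; call it $\rho_j(P)$. Let $g_j$ be the mean of $\psi(\pi^{-j}(z,z))$. Then
\begin{equation}\label{eq:gauss}
g_j=\prod_i(-q)^{\min(0,\,b_i-j)},\qquad \rho_j-\rho_{j-1}=q^j(g_j-g_{j+1}).
\end{equation}
The first formula is the usual hermitian Gauss sum. The second follows by subtraction from $g_j=(1-q^{-1})\sum_{i\ge j}q^{-i}\rho_i-q^{-j}\rho_{j-1}$. In particular,
\begin{equation}\label{eq:unit}
\rho_0(P)=1-(-q)^{-m}\quad\text{if $P$ is integral with exactly $m$ invariants equal to $0$}.
\end{equation}

\begin{lemma}\label{lem:one}
Let $P$ have rank $k+1$ and all invariants $\le1$, with $t_1(P)$ of them equal to $1$. Put $X=(-q)^{-k}$. For $a\ge1$,
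\[
\rho_a-\rho_{a-2}=(X^{-2}-X^{-1})(\rho_{a+1}-\rho_a)-\delta_{a,1}(-q)^{\val(P)}\bigl(1-(-q)^{-t_1(P)}\bigr).
\]
\end{lemma}

\begin{proof}
We have $g_j=(-q)^{\val(P)}(-X/q)^j$ for $j\ge1$, and $g_0=(-q)^{\val(P)-t_1(P)}$. So for $j\ge0$, formula \eqref{eq:gauss} gives
\[
\rho_j-\rho_{j-1}=(-q)^{\val(P)}\Bigl((1+X/q)(-X)^j-\delta_{j,0}\bigl(1-(-q)^{-t_1(P)}\bigr)\Bigr).
\]
Use this for $j=a-1$, $a$ and $a+1$.
\end{proof}

\subsection{The analytic relation}

\begin{proposition}\label{prop:ana}
The relation \eqref{eq:rel} holds for $\Den'_{n,h}$.
\end{proposition}

\begin{proof}
For each integer $j$, of either parity, form the space $\Lf_F\perp Fw_j$ with $(w_j,w_j)=\pi^j$. Define the polynomial
\[
J_j(X)=\int_{\Lf_F}\Den(I_{n,h},\Lf+\langle y+w_j\rangle,X)\,dy.
\]
Fix $k\ge0$, and put $X=(-q)^{-k}$ and $M=I_{n,h}\perp I_k$. Let $x_1,\dots,x_{n-1}$ be a basis of $\Lf$, with Gram matrix $T$. Let $\Omega$ be the set of $(v_1,\dots,v_{n-1})\in M^{n-1}$ with Gram matrix $T$, with its fibre measure. We view its elements as embeddings $\varphi\colon\Lf\to M$. Put $M_\varphi=\varphi^{-1}(M)\subset\Lf_F$, and let $P_\varphi$ be the projection of $M$ to $\varphi(\Lf)^\perp$. By \eqref{eq:proj}, Lemma \ref{lem:one} applies to $P_\varphi$, and $\val(P_\varphi)=h-\val(M_\varphi)$.

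Given $\varphi$, write a random $v_n\in M$ as $\varphi(y)+z$, where $z$ is uniform in $P_\varphi$. The last row of the Gram matrix consists of the $(y,x_i)$ and $(y,y)+(z,z)$. The map $y\mapsto((y,x_i))_i$ takes $(\Lf)^\vee$ onto $O_F^{n-1}$, so the measure on these entries is $\vol(\Lf)\,dy$. Integrating out $y$ gives
\[
\vol(\Lf)J_j(X)=\int_\Omega\rho_j(P_\varphi)\,d\varphi .
\]

If $a=1$, then $\val(\Lf)\equiv h\pmod 2$. In that case $\val(P_\varphi)$ is even, and $(-q)^{\val(P_\varphi)}=q^h\vol(\Lf)[M_\varphi:\Lf]$. So for every $a\ge1$ as in the proposition, Lemma \ref{lem:one} gives
\begin{equation}\label{eq:J}
J_a-J_{a-2}=(X^{-2}-X^{-1})(J_{a+1}-J_a)-\delta_{a,1}\,q^hR,
\end{equation}
where
\[
R=\int_\Omega[M_\varphi:\Lf]\bigl(1-(-q)^{-t_1(P_\varphi)}\bigr)\,d\varphi .
\]

To compute $R$, choose $v_1,\dots,v_{n-1}\in M$ and $w\in M^\vee$ at random. Consider the density at $(T,0,1)$ of the triple
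\[
\bigl(\,((v_i,v_j))_{i,j},\ ((w,v_i))_i,\ \pi(w,w)\,\bigr).
\]
Choose the $v_i$ first. The linear map $w\mapsto((w,v_i))_i$ has kernel $P_\varphi^\vee$, and its image has index $[M_\varphi:\Lf]$ in $O_F^{n-1}$. Applying \eqref{eq:unit} to $P_\varphi^\vee$ with the form $\pi(\,,)$, we find that the density is $R$.

Now choose $w$ first. The density of $\pi(w,w)$ at $1$ is $1-(-q)^{-h}$. For such a $w$, the map $(\cdot,w)\colon M\to O_F$ is onto, with kernel isometric to $I_{n-1,h-1}\perp I_k$. Therefore
\[
R=(1-(-q)^{-h})\Den(I_{n-1,h-1},\Lf,X),
\]
which is read as $0$ when $h=0$.

Since $k$ was arbitrary, \eqref{eq:J} is an identity of Laurent polynomials in $X$. Apply $-d/dX$ at $X=1$, and divide by $\Den(I_{n,h},I_{n,h})$. The left side becomes $\Delta\Den'_{n,h}(\Lf,x)$. By \eqref{eq:self}, the last term becomes $-\delta_{a,1}q^{1-h}\Den'_{n-1,h-1}(\Lf)$. We have $J_a(1)=0$ by parity, so by \eqref{eq:count} the remaining term becomes
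\[
\frac{J_{a+1}(1)}{\Den(I_{n,h},I_{n,h})}=\sum_{\Lambda\in H(\Lf)}\int_{\Lf_F}1_\Lambda(y+w_{a+1})\,dy .
\]
The lattice $\pr_W\Lambda$ has valuation $\le1$, so it contains $w_{a+1}$. Hence each integral equals $\vol(\Lambda\cap\Lf_F)$.
\end{proof}

\section{Horizontal parts of special cycles}\label{sec:hor}

In this section we decompose the derived cycle of $\Lf$ into curves and treat the horizontal ones. Let $\overline O$ be the ring of integers of an algebraic closure of $\breve F$. For $z\in\cN(\overline O)$ and a divisor $D$ not containing $z$, let $\Int_z(D)$ be the valuation at $z$ of an equation of $D$, with $\val(\pi)=1$.

\subsection{Decomposition into curves}
The next proposition adapts \cite[\S\S4--5]{LZ}.

\begin{proposition}\label{prop:structure}
Put $Z=\cZ(\Lf)$.
\begin{enumerate}
\item $Z$ is a $\pi$-adic formal scheme, proper over $\breve O$.
\item Its generic fibre is finite and reduced, and meets no $\cZ(v)$ or $\cY(v)$ with $v\notin\Lf_F$.
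\item Tate modules give a bijection $\Lambda\mapsto z_\Lambda$ from $H(\Lf)$ to $Z(\overline O)$. A vector $u\in\Lf_F$ lifts at $z_\Lambda$ exactly when $u\in\Lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Lemma \ref{lem:chain}, each point of $Z(\bF)$ lies on $\cZ(L')$ for an integral lattice $L'=\Lf+\pi\Gamma$ of valuation at most $2n+h$. There are finitely many such $L'$. Each $\cZ(L')_\red$ is projective, since it parametrizes isogenies of fixed height from $\bE\otimes L'$ \cite[2.22]{RZ}. So $Z_\red$ is proper.

It remains to show that the ideal of $\cN_\red$ is nilpotent on $Z\otimes\bF$. If it is not, some map $\Spf\bF[[t]]\to Z$ does not factor through $\cN_\red$. Let $X$ be the corresponding $p$-divisible group over $\bF[[t]]$. The composite $\bE\otimes\Lf\to X\to\bE\otimes(\Lf)^\vee$ is an isogeny. So the geometric generic fibre of $X$ is isogenous to $\bE^{n-1}\times X'$, where $X'$ has height two, dimension one and an action of $O_F$. This action forces $X'$ to be isoclinic, and hence $X$ is isoclinic.

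An isoclinic $p$-divisible group over $\bF[[t]]$ is isogenous to a constant one \cite{OZ}. By rigidity of quasi-isogenies, the framing therefore extends over $\Spec\bF[[t]]$. So our map comes from a morphism of the reduced scheme $\Spec\bF[[t]]$ to $\cN$. It then factors through $\cN_\red$, a contradiction.

(2) The period map sends a point of the generic fibre of $\cN$ to the hyperplane $\Fil_0$ in the scalar extension of $\bV$. It is \'etale \cite[Proposition 5.17]{RZ}. On $Z$ this hyperplane contains $\Lf$, so it is the span of $\Lf$. Thus the generic fibre of $Z$ is a closed subspace of one fibre of the period map. It is therefore reduced, and it is finite by (1). No $v\notin\Lf_F$ lies in this hyperplane, so no such $v$ lifts there. For $\cY(v)$, use $\cY(v)\subset\cZ(\pi v)$.

(3) Let $\mathcal E$ be $\cE$ with the conjugate $O_F$-action, and let $\mathbb E$ be its reduction. The subspace $\Lf_F$ splits $\bX$ orthogonally, up to isogeny, as $(\bE\otimes\Lf)\times\mathbb E$. This product lifts, with its quasi-polarization, to $X_0=(\cE\otimes\Lf)\times\mathcal E$.

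For principal polarizations, $\Hom_{O_F}(T_p\cE,T_p\mathcal E)$ has valuation $0$, whereas $\Hom_{O_F}(\bE,\mathbb E)$ has valuation $1$. So we may identify the hermitian space $\Hom_{O_F}(T_p\cE,T_pX_0)[1/\pi]$ with $V$.

A point of $Z(\overline O)$ has the same Hodge filtration as $X_0$, since $\Fil_1$ is the annihilator of $\Fil_0$. So its framing lifts to a quasi-isogeny $X\to X_0$ (see \cite[Proposition 5.37]{RZ}). By Tate's theorem \cite{Tat}, groups with $O_F$-action and a quasi-isogeny to $X_0$ correspond to lattices $\Lambda=\Hom_{O_F}(T_p\cE,T_pX)\subset V$. By the same theorem, a quasi-homomorphism is a homomorphism exactly when it preserves Tate modules. Hence $X$ has a polarization of type $h$ exactly when $\Lambda$ is a vertex lattice of type $h$, and $u\in\Lf_F$ lifts exactly when $u\in\Lambda$. Strictness and the signature are invariant under isogeny over $\overline O$.
\end{proof}

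\begin{proposition}\label{prop:dec}
Let $x_1,\dots,x_{n-1}$ be a basis of $\Lf$. There are finitely many smooth projective curves $C_i\to\cN_\red$ and integers $m_i$ such that
\[
\chi\bigl(\cO_{\cZ(x_1)}\ot\cdots\ot\cO_{\cZ(x_{n-1})}\ot\cO_D\bigr)
=\sum_{\Lambda\in H(\Lf)}\Int_{z_\Lambda}(D)+\sum_im_i\Int_{C_i}(D)
\]
whenever $D=\cZ(v)$ or $D=\cY(v)$ with $v\notin\Lf_F$.
\end{proposition}

\begin{proof}
Work in a noetherian open neighbourhood of $Z$. The dimension of a coherent sheaf is the largest dimension of a stalk. Call a sheaf supported on $Z$ if a power of the ideal of $Z$ kills it. By Proposition \ref{prop:structure}, the $\pi$-power torsion of such a sheaf is a successive extension of sheaves on the scheme $Z_\red$, and the quotient has dimension $\le1$. In the Grothendieck group of sheaves supported on $Z$, let $K_{\le1}$ be the subgroup generated by those of dimension $\le1$.

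We claim that $\cF\ot\cO_{D_1}\ot\cdots\ot\cO_{D_j}$ lies in $K_{\le1}$ whenever the $D_i$ are effective Cartier divisors, $\dim\cF\le j+1$, and $\cF|_{D_1\cap\dots\cap D_j}$ is supported on $Z$. We use induction on $j$; the case $j=0$ is clear. Let $\cF_i\subset\cF$ be the subsheaf killed by a power of the ideal of $D_1\cap\dots\cap D_i$, with $\cF_0=\cF$. An equation of $D_i$ is a nonzerodivisor on $\cF_{i-1}/\cF_i$. So tensoring this quotient with $\cO_{D_i}$ lowers its dimension, and induction applies.

The remaining sheaf $\cF_j$ is supported on $Z$. We may therefore assume that it has dimension $\le1$, or that it is a sheaf on $Z_\red$. The first case is clear. In the second, multiplication by $1-[\cO(-D_i)]$ lowers the dimension filtration, as on any scheme of finite type over a field. This proves the claim.

Take $\cF=\cO_\cN$. We find that $\cO_{\cZ(x_1)}\ot\cdots\ot\cO_{\cZ(x_{n-1})}$ is an integral combination of closed points, normalized curves in $Z_\red$, and the normalizations $\Spf O_{K}$ of the horizontal components of $Z$. Each horizontal component has coefficient one: by Proposition \ref{prop:structure}(2), the $n-1$ equations form a regular system of parameters at its generic point.

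Finally, intersect with $D$. A closed point contributes $0$, a curve $C$ contributes $\Int_C(D)$, and $\Spf O_K$ contributes the sum of $\Int_z(D)$ over its $[K:\breve F]$ points in $\overline O$.
\end{proof}

\subsection{The relation on a horizontal curve}\label{sec:qc}
We use two facts about $\cN_2^{[0]}$, which rest on Gross's theory of quasi-canonical lifts \cite{Gro}. They are \cite[Proposition 8.1 and Theorem 1.1(iv)]{KR}; for $F_0\ne\mathbb Q_p$ see \cite{Liu} and \cite[\S4]{LZ}.
\begin{itemize}
\item If $\val(u)=s\ge0$, then $\cZ(u)-\cZ(\pi^{-1}u)$ is the formal spectrum of the ring of integers of an extension of $\breve F$. Its degree is $e_0=1$ for $s=0$, and $e_s=q^s+q^{s-1}$ for $s\ge1$.
\item If $L$ has invariants $b<c$, then
\begin{equation}\label{eq:KR}
\Int_{2,0}(L)=\tfrac12\sum_{l=0}^bq^l(b+c+1-2l).
\end{equation}
\end{itemize}
Formula \eqref{eq:KR} also holds for $c=b-1$, since the term $l=b$ then vanishes.

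\begin{proposition}\label{prop:hor}
Let $z=z_\Lambda$ and $\phi=\Int_z(\cZ(\cdot))$. If $x\perp\Lf$ and $a=\val(x)\ge1$, then
\begin{equation}\label{eq:hor}
\Delta\phi(x)=\vol(\Lambda\cap\Lf_F)-q^{1-h}\Int_z(\cY(\pi^{-a}x)).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: $(n,h)=(2,0)$.} Write $\Lambda\cap\Lf_F=\langle u\rangle$ and $s=\val(u)$. Then $z$ lies on $\cZ(u)-\cZ(\pi^{-1}u)$, so
\[
e_s\phi(v)=\Int_{2,0}(\langle u,v\rangle)-\Int_{2,0}(\langle\pi^{-1}u,v\rangle).
\]
Valuations on $Fu$ and $Fx$ have opposite parity. So $R_l=\langle u\rangle+\{v:\val(v)\ge l\}$ is a lattice, and it is the sum of its intersections with these two lines. We claim that
\begin{equation}\label{eq:qc}
e_s\phi=\sum_{0\le l<s}q^l\,1_{R_l}+e_s\sum_{l>s,\ l\not\equiv s\ (2)}1_{R_l}.
\end{equation}

Both sides are invariant under translation by $\langle u\rangle$. So we may assume that the component of $v$ in $Fu$ is zero or has valuation $<s$. Then $b=\val(v)$ differs from $s$, and $v\in R_l$ exactly when $l\le b$.

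If $b<s$, then $\val((u,v))>b$, so $v$ splits off from both lattices. Their invariants are $(b,c)$ and $(b,c-2)$ for some $c>b$, and \eqref{eq:KR} gives $\sum_{0\le l\le b}q^l$. If $b>s$, then $v\perp u$. The invariants are $(s,b)$ and $(s-2,b)$, and \eqref{eq:KR} gives $\sum_{0\le l<s}q^l+e_s(b-s+1)/2$. This proves \eqref{eq:qc}.

Now $\Delta1_{R_l}(x)$ equals $\vol(R_l\cap Fu)$ if $l\in\{a-1,a\}$, and $0$ otherwise. If $a>s$, only $l=a$ contributes to \eqref{eq:qc}, and it gives $e_sq^{-s}$. If $1\le a<s$, the terms $l=a-1$ and $l=a$ give $1+q^{-1}=e_sq^{-s}$. We also allow $a=0$. Then the summand $1$ is missing, and $e_s\phi(x)=1$. Thus
\begin{equation}\label{eq:rank2}
\Delta\phi(x)=\vol(\langle u\rangle)-\delta_{a,0}\Int_z(\cZ(x))\qquad(a\ge0).
\end{equation}
For $a\ge1$ this is \eqref{eq:hor}, by Lemma \ref{lem:basic}(2).

\emph{Step 2: $(n,h)=(2,2)$.} Multiplying the polarization by $\pi$ identifies $\cN_2^{[0]}$ with $\cN_2^{[2]}$. This raises the valuations of vectors by one and divides the measure on $\Lf_F$ by $q$. It preserves the $\cZ$-divisors, and on $\cN_2^{[2]}$ we have $\cY(\pi^{-1}x)=\cZ(x)$. So \eqref{eq:rank2} becomes \eqref{eq:hor}.

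\emph{Step 3: the general case.} Suppose that $\Lambda=\Lambda_1\perp\Lambda_2$ with $\Lambda_2\subset\Lf_F$ of type $h_2$. By Tate's theorem, $X=X_1\times(\cE\otimes\Lambda_2)$. Here $X_1$ is the point $z_1$ attached to $\Lambda_1$ on a Rapoport--Zink space of type $h-h_2$. For the corresponding decomposition of $\bV$,
\[
\phi(v_1+v_2)=\Int_{z_1}(\cZ(v_1))\,1_{\Lambda_2}(v_2),\qquad
\Int_z(\cY(\pi^{-a}x))=\Int_{z_1}(\cY(\pi^{-a}x)).
\]
So each term of \eqref{eq:hor} for $\Lambda$ is $\vol(\Lambda_2)=q^{-h_2}$ times the same term for $\Lambda_1$. We may therefore remove or add such summands freely.

Let $w$ generate $\Lambda\cap W$. If $w\notin\pi\Lambda^\vee$, choose $w'\in\Lambda$ with $(w,w')=1$. One of $\langle w\rangle$ and $\langle w,w'\rangle$ is then unimodular, hence an orthogonal summand, and we take it as $\Lambda_1$. If $w\in\pi\Lambda^\vee$, apply the same argument to $\pi^{-1}w\in\Lambda^\vee$ with the form $\pi(\,,)$, and dualize. This gives a summand $\Lambda_1$ isometric to $I_{1,1}$ or $I_{2,2}$. If $\Lambda_1$ has rank one, add a second copy of it as $\Lambda_2$. We are now in Step 1 or Step 2.
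\end{proof}

\section{Local modularity}\label{sec:mod}

In this section we prove Theorem \ref{thm:mod}. Let $C$ be a smooth connected projective curve over $\bF$, and put $r=q^2=\#\kappa$.

\subsection{A finite Fourier transform}
Let $E$ be a finite-dimensional $\kappa$-vector space. On $E\otimes_\kappa\cO_C$, let $\tau$ raise coordinates to the $r$-th power. For a subbundle $\cA$, write $\tau\cA$ for its pullback by the $r$-Frobenius. It is a subbundle of degree $r\deg\cA$.

Suppose that $\cA$ has rank $d$, and that $\cA$ and $\tau\cA$ lie in a subbundle $\cB$ of rank $d+1$. For $x\in E$, let $Z_x\subset C$ be the zero scheme of $x$ in $(E\otimes\cO_C)/\cA$. For a linear form $\ell$ on $E$, let $Y_\ell\subset C$ be the zero scheme of $\ell|_\cB$. Define
\[
\mu(x)=\begin{cases}\deg Z_x&\text{if }Z_x\ne C,\\ \deg(\cB/\cA)&\text{if }Z_x=C,\end{cases}
\qquad
\nu(\ell)=\begin{cases}\deg Y_\ell&\text{if }Y_\ell\ne C,\\ -\deg(\cB/\tau\cA)&\text{if }Y_\ell=C.\end{cases}
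\]

\begin{lemma}\label{lem:toy}
For every nontrivial additive character $\bar\psi$ of $\kappa$ and every $\ell$,
\[
\sum_{x\in E}\bar\psi(\ell(x))\mu(x)=-r^d\nu(\ell).
\]
\end{lemma}

\begin{proof}
Put $b=\deg(\cB/\tau\cA)=\deg\cB-r\deg\cA$. We first show that
\begin{equation}\label{eq:affine}
\sum_{\ell(x)=1}\mu(x)=r^{d-1}(b+\nu(\ell)).
\end{equation}
Both sides vanish if $\ell|_\cB=0$ or $d=0$. Otherwise $\cB_\ell=\ker(\ell|_\cB)$ is a subbundle of rank $d$ and degree $\deg\cB+\nu(\ell)$. Let $\mathbb P$ be the bundle of lines in $\cA$, a smooth projective variety of dimension $d$. For a local generator $u$ of $\cO_{\mathbb P}(-1)$, the vector
\[
\tau u-\ell(u)^{r-1}u
\]
lies in $\cB$, is killed by $\ell$, and is homogeneous of degree $r$ in $u$. It therefore defines a section of $\cB_\ell\otimes\cO_{\mathbb P}(r)$. The top Chern class of this bundle has degree
\[
-r^d\deg\cA+r^{d-1}\deg\cB_\ell=r^{d-1}(b+\nu(\ell)).
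\]

The section has no zero with $\ell(u)=0$. Elsewhere we normalize $u$ by $\ell(u)=1$, and the equation becomes $\tau u=u$. In the affine space attached to $E$, this equation defines the reduced finite set $E$. So the zero scheme is the disjoint union of the $Z_x$ with $\ell(x)=1$.

A finite $Z_x$ contributes its length to the top Chern class. If $Z_x=C$, then $\cO_{\mathbb P}(1)$ is trivial on it, and its normal bundle is $\cA_\ell=\ker(\ell|_\cA)$. By the excess intersection formula \cite[\S\S6.3, 14.1]{Ful}, it contributes $\deg(\cB_\ell/\cA_\ell)=\deg(\cB/\cA)$. This proves \eqref{eq:affine}.

Apply \eqref{eq:affine} to $E\oplus\kappa$, with the subbundles $\cA\oplus\cO_C\subset\cB\oplus\cO_C$ and the second projection as linear form. We get $\sum_{x\in E}\mu(x)=r^db$. Since $\mu$ is invariant under $\kappa^\times$,
\[
\sum_x\bar\psi(\ell(x))\mu(x)=\sum_x\mu(x)-r\sum_{\ell(x)=1}\mu(x)=-r^d\nu(\ell).\qedhere
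\]
\end{proof}

\subsection{Special divisors on a vertical curve}

\begin{proof}[Proof of Theorem \ref{thm:mod}]
Let $X$ be the pullback to $C$ of the universal object. Take $\Gamma$ and $d$ from Lemma \ref{lem:chain}, applied at a geometric generic point of $C$, and put $G=\bE\otimes\Gamma$. The framing gives quasi-isogenies
\[
\beta\colon X\to G,\qquad \alpha=\pi\beta^{-1}\colon G\to X .
\]
They are isogenies at the generic point. This is a closed condition \cite[Proposition 2.9]{RZ}, so they are isogenies over $C$. Hence $\pi\Gamma_\bF\subset A\subset B\subset\Gamma_\bF$ at every closed point. By Lemma \ref{lem:basic}(1), the dimension $d$ is the same at all points.

\emph{Step 1: the bundles.} Put $E=\Gamma/\pi\Gamma$, so that $D_0(G)=E\otimes_\kappa\cO_C$. The operator $\mathsf F$ sends $x\epsilon_1$ to $x\epsilon_0$. It identifies $\sigma^*D_1(G)$ with $D_0(G)$, where $\sigma$ is the $q$-Frobenius. Define
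\[
\cA=\beta(\Fil_0X)\subset\cB=\beta(D_0X)\subset D_0(G),\qquad
\cA'=\alpha^{-1}(0)\subset\cB'=\alpha^{-1}(\Fil_1X)\subset D_1(G).
\]

Consider a closed point, in the notation of \S\ref{sec:dieu}. There $\beta$ is induced by the identity of the isocrystal, and $\alpha$ by multiplication by $\pi$. We have $\Fil_0X=A/\pi B$ and $\Fil_1X=\mathsf VB/\pi M_1$. So the four fibres are the images of the lattices
\[
A,\qquad B,\qquad M_1=\mathsf F^{-1}\tau A,\qquad \pi^{-1}\mathsf VB=\mathsf F^{-1}B .
\]
Their dimensions are constant, so all four sheaves are subbundles, and
\begin{equation}\label{eq:frob}
\sigma^*\cA'=\tau\cA,\qquad\sigma^*\cB'=\cB .
\end{equation}
In particular, Lemma \ref{lem:toy} applies to $\cA\subset\cB$.

Since $\pi\Gamma_\bF\subset A$, the kernel of $\beta$ on $D_0X$ lies in $\Fil_0X$. Since $B\subset\Gamma_\bF$, the image of $\alpha$ contains $\Fil_1X$. Thus
\begin{equation}\label{eq:lines}
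\Fil_0X=\beta^{-1}\cA,\quad\Lie_0X\cong\cB/\cA,\qquad
\Fil_1X=\alpha\cB'\cong\cB'/\cA'.
\end{equation}

\emph{Step 2: the $\cZ$-divisors.} If $\cZ(x)$ meets $C$, then $x\in\Gamma$. For $x\in\Gamma$ with image $\bar x\in E$, we claim that $\cZ(x)$ pulls back to $Z_{\bar x}$ as a scheme. The closed points agree by \S\ref{sec:dieu}.

Let $S\subset S'$ be consecutive infinitesimal neighbourhoods of such a point, and suppose that both schemes contain $S$. The homomorphism $\beta x\colon\bE\to G$ is constant, so $\beta(D(x)\epsilon_0)=\bar x$ over $S'$. By \eqref{eq:GM} and \eqref{eq:lines}, $x$ lifts to $S'$ exactly when $\bar x\in\cA$ over $S'$. The claim follows by induction. When $Z_{\bar x}=C$, we use \eqref{eq:normal} and \eqref{eq:lines} to compute the degree. In all cases,
\[
\Int_C(\cZ(x))=1_\Gamma(x)\,\mu(\bar x).
\]

\emph{Step 3: the $\cY$-divisors.} If $\cY(y)$ meets $C$, then the constant map $y^*\alpha\colon G\to\bE$ is a homomorphism, that is, $y\in(\pi\Gamma)^\vee$. For such $y$, this map induces the form $\ell_y=\pi(\cdot,y)\bmod\pi$ on $D_0(G)$. On $D_1(G)$ it induces a form $\ell'_y$ with $\sigma^*\ell'_y=\ell_y$.

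The pullback of $\cY(y)$ is the zero scheme of $\ell'_y|_{\cB'}$. Indeed, the closed points agree by \S\ref{sec:dieu} and \eqref{eq:frob}. For $S\subset S'$ as in Step 2, we have $D(y^*)\Fil_1X=D(y^*)\alpha\cB'=\ell'_y(\cB')$, so \eqref{eq:GM} applies again. Pullback by $\sigma$ multiplies degrees by $q$. So \eqref{eq:normal}, \eqref{eq:frob} and \eqref{eq:lines} give
\[
q\Int_C(\cY(y))=1_{(\pi\Gamma)^\vee}(y)\,\nu(\ell_y).
\]

\emph{Step 4: the transform.} Put $\bar\psi(c)=\psi(\pi^{-1}\mathrm{tr}_{F/F_0}c)$. By Lemmas \ref{lem:toy} and \ref{lem:chain}, the Fourier transform of $\Int_C(\cZ(\cdot))$ at $y$ is
\[
\vol(\pi\Gamma)\,1_{(\pi\Gamma)^\vee}(y)\sum_{\bar x\in E}\bar\psi(\ell_y(\bar x))\mu(\bar x)
=-q^{-(2d+1+h)}\,q^{2d}\,q\,\Int_C(\cY(y)).
\]
The constant on the right is $-q^{-h}$.
\end{proof}

\begin{corollary}\label{cor:vert}
Let $\phi=\Int_C(\cZ(\cdot))$. If $x\perp\Lf$ and $a=\val(x)\ge1$, then
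\[
\Delta\phi(x)=-q^{1-h}\Int_C(\cY(\pi^{-a}x)).
\]
\end{corollary}

\begin{proof}
The function $\Phi(w)=\int_{\Lf_F}\phi(y+w)\,dy$ is an $O_F^\times$-invariant Schwartz function on $Fx$. Its Fourier transform is $\widehat\phi|_{Fx}$. Every such function satisfies
\[
\Phi(x)-\Phi(\pi^{-1}x)=q^a\bigl(\widehat\Phi(\pi^{-a}x)-\widehat\Phi(\pi^{-a-1}x)\bigr).
\]
Indeed, it suffices to check this for the indicator function of a lattice. Both sides are $1$ if that lattice is $\langle x\rangle$, and $0$ otherwise. Now apply Theorem \ref{thm:mod}. By Lemma \ref{lem:basic}(2), the second term on the right vanishes, and so does the first unless $a=1$.
\end{proof}

\section{The proof of the main theorem}\label{sec:proof}

We first finish the proof of Theorem \ref{thm:rel}.

\begin{proposition}\label{prop:geo}
The relation \eqref{eq:rel} holds for $\Int_{n,h}$.
\end{proposition}

\begin{proof}
Sum Proposition \ref{prop:hor} and Corollary \ref{cor:vert} over the curves of Proposition \ref{prop:dec}. We obtain
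\[
\Delta\Int_{n,h}(\Lf,x)=\sum_{\Lambda\in H(\Lf)}\vol(\Lambda\cap\Lf_F)
-q^{1-h}\chi\bigl(\cO_{\cZ(x_1)}\ot\cdots\ot\cO_{\cZ(x_{n-1})}\ot\cO_{\cY(\pi^{-a}x)}\bigr).
\]
By Lemma \ref{lem:basic}, the Euler characteristic is $\Int_{n-1,h-1}(\Lf)$ if $a=1$ and $h\ge1$, and is $0$ otherwise.
\end{proof}

Next we determine the solutions of the homogeneous relation.

\begin{lemma}\label{lem:corr}
If $a=\val(x)\ge1$, then $\Delta\Den_{n,t}(\Lf,x)=\delta_{a,1}\,q^{1-t}\Den_{n-1,t-1}(\Lf)$. Here the right side is $0$ for $t=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:count}, the left side is the sum of $\vol(\Lambda\cap\Lf_F)$ over the vertex lattices $\Lambda\supset\Lf$ of type $t$ in $\bV$ with $\pr_{Fx}\Lambda=\langle x\rangle$. By \eqref{eq:proj}, this condition forces $a=1$ and $x\in\pi\Lambda^\vee\subset\Lambda$. So it means that $\Lambda=\Lambda^\flat\perp\langle x\rangle$, with $\Lambda^\flat\supset\Lf$ a vertex lattice of type $t-1$. Each such $\Lambda^\flat$ has volume $q^{1-t}$.
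\end{proof}

\begin{lemma}\label{lem:unique}
Let $f$ be a function of rank $n$ lattices in $\bV$ that vanishes on nonintegral lattices and on vertex lattices. If $\Delta f(\Lf,x)=0$ for all $\Lf$ and all nonzero $x\perp\Lf$ with $\val(x)\ge2$, then $f=0$.
\end{lemma}

\begin{proof}
Suppose not. Among the lattices with $f(L)\ne0$, consider those of least valuation, and choose one whose largest invariant $a$ is as large as possible. Then $a\ge2$. Write $L=\Lf\perp\langle x\rangle$ with $\val(x)=a$.

The lattices $\Lf+\langle y+\pi^{-1}x\rangle$ have valuation $\val(L)-2$, so $f$ vanishes on them. The lattice $L_y=\Lf+\langle y+x\rangle$ has valuation $\val(L)$. If $y\notin\Lf$, then $\pi^{-a}x\in L_y^\vee$ while $x\notin L_y$. So $L_y$ has an invariant larger than $a$, and $f(L_y)=0$. Hence $0=\Delta f(\Lf,x)=\vol(\Lf)f(L)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
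Let $t$ and $t'$ run over the integers in $[0,n]$ of parity opposite to $h$. By \eqref{eq:count}, $\Den_{n,t}(I_{n,t'})$ is $1$ for $t=t'$ and $0$ for $t>t'$. So the $\Den_{n,t}$ are linearly independent, and there are unique constants $b_{n,h,t}$ such that
\begin{equation}\label{eq:final}
\Int_{n,h}-\Den'_{n,h}=\sum_tb_{n,h,t}\Den_{n,t}
\end{equation}
on vertex lattices. By Theorem \ref{thm:rel} and Lemma \ref{lem:corr}, the difference of the two sides satisfies the hypotheses of Lemma \ref{lem:unique}. Hence \eqref{eq:final} holds on all lattices.

Apply $\Delta$ to \eqref{eq:final} with $\val(x)=1$, and compare the coefficients of $\Den_{n-1,t-1}(\Lf)$. For $t\ge1$, Theorem \ref{thm:rel} and Lemma \ref{lem:corr} give
\begin{equation}\label{eq:b}
b_{n,0,t}=0,\qquad b_{n,h,t}=(-q)^{t-h}\,b_{n-1,h-1,t-1}\quad(h\ge1).
\end{equation}
Descending $h$ times, we see that $b_{n,h,t}=0$ for $t>h$. By Lemma \ref{lem:basic}(1), $\Int_{n,h}$ vanishes on the vertex lattices of type less than $h$. So the remaining $b_{n,h,t}$ solve the system that defines the $c_{n,h,t}$. Thus \eqref{eq:final} reads $\Int_{n,h}=\partial\!\Den_{n,h}$.

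It remains to evaluate the constants. Choosing unit vectors one at a time and using \eqref{eq:unit}, we get
\[
\Den(I_{n,h},I_n,X)=\prod_{i=1-h}^{n-h}(1-(-q)^{-i}X).
\]
For odd $h$, this and \eqref{eq:self} give
\[
c_{n,h,0}=-\Den'_{n,h}(I_n)=\frac{(-q)^{-h(h+1)/2}}{1-(-q)^{-h}}.
\]
By \eqref{eq:b}, $c_{n,h,t}=(-q)^{-t(h-t)}c_{n-t,h-t,0}$, which is the stated value.
\end{proof}

\begin{thebibliography}{HLSY}

\bibitem[Cho18]{Cho18} S. Cho, \emph{The basic locus of the unitary Shimura variety with parahoric level structure, and special cycles}, arXiv:1807.09997.

\bibitem[Cho22]{Cho22} S. Cho, \emph{Special cycles on unitary Shimura varieties with minuscule parahoric level structure}, Math. Ann. 384 (2022).

\bibitem[CHZ]{CHZ} S. Cho, Q. He and Z. Zhang, \emph{On the Kudla--Rapoport conjecture for unitary Shimura varieties with maximal parahoric level structure at unramified primes}, arXiv:2312.16906.

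\bibitem[Din]{Din} Z. Ding, \emph{A toy model of shtukas}, arXiv:1802.04482.

\bibitem[FYZ]{FYZ} T. Feng, Z. Yun and W. Zhang, \emph{Modularity of higher theta series I: cohomology of the generic fiber}, preprint, 2023.

\bibitem[Ful]{Ful} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[GY]{GY} W. T. Gan and J.-K. Yu, \emph{Group schemes and local densities}, Duke Math. J. 105 (2000).

\bibitem[G\"or]{Gor} U. G\"ortz, \emph{On the flatness of models of certain Shimura varieties of PEL-type}, Math. Ann. 321 (2001).

\bibitem[Gro]{Gro} B. Gross, \emph{On canonical and quasi-canonical liftings}, Invent. Math. 84 (1986).

\bibitem[HLSY]{HLSY} Q. He, C. Li, Y. Shi and T. Yang, \emph{A proof of the Kudla--Rapoport conjecture for Kr\"amer models}, Invent. Math. 234 (2023).

\bibitem[HZ]{HZ} Q. He and B. Zhu, \emph{Kudla--Rapoport conjecture for the product of Drinfeld spaces}, arXiv:2612.03101.

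\bibitem[How]{How} B. Howard, \emph{Linear invariance of intersections on unitary Rapoport--Zink spaces}, Forum Math. 31 (2019).

\bibitem[KR]{KR} S. Kudla and M. Rapoport, \emph{Special cycles on unitary Shimura varieties I. Unramified local theory}, Invent. Math. 184 (2011).

\bibitem[LZ]{LZ} C. Li and W. Zhang, \emph{Kudla--Rapoport cycles and derivatives of local densities}, J. Amer. Math. Soc. 35 (2022).

\bibitem[LZ2]{LZ2} C. Li and W. Zhang, \emph{On the arithmetic Siegel--Weil formula for GSpin Shimura varieties}, Invent. Math. 228 (2022).

\bibitem[Liu]{Liu} Y. Liu, \emph{Arithmetic theta lifting and $L$-derivatives for unitary groups, II}, Algebra Number Theory 5 (2011).

\bibitem[Luo]{Luo} Y. Luo, \emph{Kudla--Rapoport conjecture for unramified maximal parahoric level}, arXiv:2504.18528.

\bibitem[OZ]{OZ} F. Oort and T. Zink, \emph{Families of $p$-divisible groups with constant Newton polygon}, Doc. Math. 7 (2002).

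\bibitem[RZ]{RZ} M. Rapoport and T. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, Princeton University Press, 1996.

\bibitem[San]{San} S. Sankaran, \emph{Improper intersections of Kudla--Rapoport divisors and Eisenstein series}, J. Inst. Math. Jussieu 16 (2017).

\bibitem[Tat]{Tat} J. Tate, \emph{$p$-divisible groups}, Proc. Conf. Local Fields (Driebergen, 1966), Springer, 1967.

\bibitem[Vol]{Vol} I. Vollaard, \emph{The supersingular locus of the Shimura variety for $\mathrm{GU}(1,s)$}, Canad. J. Math. 62 (2010).

\bibitem[Zha]{Zha} Z. Zhang, \emph{Maximal parahoric arithmetic transfers, resolutions and modularity}, Duke Math. J. 174 (2025).

\end{thebibliography}

\end{document}
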